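# Treschev's billiard is analytic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Treschev found formal power series describing a billiard in $\mathbb R^{d+1}$ whose dynamics near a 2-periodic orbit is conjugate to a rigid rotation. He conjectured that they converge for Diophantine frequencies. We prove this conjecture in every dimension, for all Bruno frequencies. We also remove the symmetry assumptions: one of the two mirrors can be prescribed arbitrarily. Finally, we show that an arithmetic condition is needed, since Treschev's series diverges for a Baire-generic frequency.

## 1. Introduction

### The problem

Consider two mirrors $x_{d+1}=\pm f(x)$ in $\mathbb R^{d+1}$, where $x\in\mathbb R^d$, $f(0)=1$, and $f$ is *totally even*, that is, even in each variable. The vertical segment between them is a 2-periodic billiard orbit. Describe nearby orbits by the horizontal coordinates of their impact points. The billiard map $(x,x')\mapsto(x',x'')$ is then generated by
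$$L(x,x')=\sqrt{|x-x'|^2+(f(x)+f(x'))^2}.$$

For $(u,v)\in\mathbb R^d\times\mathbb R^d$ and $\theta\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, let $R_\theta$ rotate each plane $(u_j,v_j)$ by the angle $\theta_j$. Fix $\omega\in\mathbb T^d$, and write $R=R_\omega$ and $\phi^\pm=\phi\circ R^{\pm1}$. If $\chi(u,v)=u+\dots$, then $(\chi,\chi^+)$ intertwines $R$ and the billiard map exactly when
$$\partial_1L(\chi,\chi^+)+\partial_1L(\chi,\chi^-)=0. \tag{1}$$

Call $\omega$ *nonresonant* if $e^{ik\cdot\omega}\ne1$ for all $k\in\mathbb Z^d\setminus\{0\}$. Call it *Bruno* if moreover
$$\sum_{m\ge0}2^{-m}\log\Omega(2^m)<\infty,\qquad \Omega(N)=1+\max_{0<|k|_1\le N}|e^{ik\cdot\omega}-1|^{-1}.$$
Every Diophantine vector is Bruno, so Bruno vectors have full measure.

For nonresonant $\omega$, equation (1) has a formal solution. Its boundary series is unique:
$$f_\omega(x)=1-\tfrac12\sum_j s_jx_j^2+\dots,\qquad s_j=\sin^2(\omega_j/2).$$

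### Previous results

Treschev constructed the formal solution for $d=1$ in [T1, T2] and for all $d$ in [T3]. The underlying triangular relation between the boundary and the Birkhoff normal form goes back to Colin de Verdière [CdV]. On numerical evidence, Treschev conjectured convergence for Diophantine $\omega$ [T3, Conjecture 1].

The question matters because of the Birkhoff–Poritsky conjecture, which says that only ellipses are integrable. The rigidity theorems of [ADK, KS, BM] concern essential invariant curves. Convergence would show that no such rigidity holds for integrability near a periodic orbit.

The best previous results are for $d=1$ and allow factorial growth of the coefficients $q_n$ of the support function.

- Wang and Zhang [WZ] proved $|q_n|\le C^nn^{\alpha n}$ for every $\alpha>5/4$, for Diophantine frequencies.
- Koval [K] obtained $\alpha=1$ for frequencies of bounded type. He treats a more general problem, in which an odd part of the boundary and a nonlinear normal form are prescribed, and proves that its solution typically diverges. That theorem needs $q_3\neq0$, so it does not cover Treschev's series. For the latter he conjectured the bound for every $\alpha>0$.

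To my knowledge, neither convergence nor divergence of $f_\omega$ had been proved for any nonresonant $\omega$.

### New results

**Theorem A (Treschev's conjecture).** *Let $d\ge1$ and let $\omega$ be Bruno. Then $f_\omega$ converges near $0$, and (1) has a convergent solution $\chi=u+\dots$. Thus the billiard map is real-analytically conjugate to $R_\omega$ near the periodic orbit.*

The mirror has nonzero curvature, so its support function is analytic too. Hence the bounds above hold with $\alpha=0$.

The next theorem assumes no symmetry.

**Theorem B.** *Let $\Gamma,\Gamma'$ be germs of real-analytic hypersurfaces in $\mathbb R^{d+1}$ at the two ends of a common normal segment. Suppose that the return map to $\Gamma$ has eigenvalues $e^{\pm i\omega_j}$ at this 2-periodic orbit, with $\omega$ Bruno. Then there is an analytic germ $\widetilde\Gamma$, with the same 3-jet as $\Gamma$, such that the return map of the billiard between $\widetilde\Gamma$ and $\Gamma'$ is analytically conjugate to $R_\omega$.*

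*If the original return map is conjugate to $R_\omega$ modulo terms of degree greater than $n$, where $n\ge2$, then $\widetilde\Gamma$ can be given the same $(n+1)$-jet as $\Gamma$.*

**Theorem C.** *For every $d\ge1$, the series $f_\omega$ diverges for all $\omega$ in a dense $G_\delta$ set of nonresonant frequencies.*

**Corollary D.** *For every Bruno $\omega$ there is a $C^\infty$ strictly convex table in $\mathbb R^{d+1}$, not an ellipsoid, with a 2-periodic orbit near which the return map is analytically conjugate to $R_\omega^2$. In the plane, such tables accumulate on the disc in the $C^\infty$ topology.*

These closed tables are analytic near the two impact points. I do not claim that they can be made analytic everywhere, or that the Bruno condition is optimal.

### The idea

As in [WZ], we use a Newton scheme that doubles the order of the error, and we compute the correction of the mirror from Treschev's averaged action. The obstacle identified in [WZ] is that this correction is given by an operator that is unbounded in their analytic norms.

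We remove the obstacle by treating the parametrization of the mirror as an unknown. By time reversal, the parameter can be chosen so that the impact point is
$$X(u,v)=u+O(|v|^2).$$
If such an $X$ is close to $u$, it maps a complex Euclidean ball into the ball of *the same radius*. On these balls the averaging operator, which is of Abel type, can be inverted with only a polynomial loss in the degree (Lemma 4). After this, the classical scheme of Rüssmann [R] and Bruno [B] converges.

Theorem C has a different proof. A congruence modulo $p$ shows that the coefficients, as functions of the multiplier, have poles at all roots of unity of odd prime order $p$.

## 2. Formal solutions

We write $O_k$ for a formal series with no terms of degree less than $k$. Truncations are denoted by $\phi_{\le N}$ and $\phi_{<N}$. In Sections 2–5, $\omega$ is nonresonant.

### The setting

Let $\mathcal L(P,P')=\mathcal L(P',P)$ be real-analytic near $0$, where $P=(x,y)\in\mathbb R^d\times\mathbb R$. Give $x,x'$ weight 1 and $y,y'$ weight 2. Assume that $\mathcal L$ equals
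$$\mathcal L_0=\tfrac12(y+y')+\sum_jb_j\Big(\tfrac12(x_j^2+x_j'^2)\cos\omega_j-x_jx_j'\Big),\qquad b_j\ne0, \tag{2}$$
plus terms of weight at least 3. Section 5 puts our billiards in this form.

A *pair* $(\gamma,X)$ consists of real formal series
$$\gamma(a)=(h(a),F(a)),\quad h=a+O_2,\quad F=O_3,\qquad X(u,v)=u+O_2,$$
where $a\in\mathbb R^d$. It is a *graph pair* if $h=\mathrm{id}$. For a scalar series $g$, we write $\gamma+g=(h,F+g)$.

Put $L_\gamma(a,a')=\mathcal L(\gamma(a),\gamma(a'))$ and
$$E(\gamma,X)=\partial_1L_\gamma(X,X^+)+\partial_1L_\gamma(X,X^-)=Dh(X)^TV+W\,\nabla F(X), \tag{3}$$
where
$$(V,W)=\partial_P\mathcal L(\gamma(X),\gamma(X^+))+\partial_P\mathcal L(\gamma(X),\gamma(X^-)).$$
For every pair, $V=O_2$, $W=1+O_1$ and $E=O_2$. A *solution* is a pair with $E=0$.

Let $\iota(u,v)=(u,-v)$. Since $\iota R=R^{-1}\iota$, we have $E(\gamma,X\circ\iota)=E(\gamma,X)\circ\iota$. A pair is *reversible* if $X\circ\iota=X$. It is *normalized* if it is reversible and $X(u,0)=u$.

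We say that we are in the *symmetric case* if, for every diagonal matrix $\varsigma$ with entries $\pm1$, the function $\mathcal L$ is invariant under $(x,x')\mapsto(\varsigma x,\varsigma x')$ and
$$h\circ\varsigma=\varsigma h,\qquad F\circ\varsigma=F,\qquad X(\varsigma u,\varsigma v)=\varsigma X(u,v).$$

### Basic identities

Let $\psi=\mathrm{id}+O_2$ be a change of the parameter $a$, and let $\Psi=\mathrm{id}+O_2$ commute with $R$. Then
$$E(\gamma\circ\psi,X)=D\psi(X)^TE(\gamma,\psi\circ X),\qquad E(\gamma,X\circ\Psi)=E(\gamma,X)\circ\Psi. \tag{4}$$

Let $k\ge2$. Formula (3) shows that
$$\text{changing $\gamma$ by $O_{k+1}$ and $X$ by $O_k$ changes $E$ by $O_k$.} \tag{5}$$
More precisely, if $g=O_{k+1}$ and $\eta=O_k$, then
$$E(\gamma+g,X+\eta)=E(\gamma,X)+\mathcal J\eta+\nabla g(u)+O_{k+1}, \tag{6}$$
where $(\mathcal J\eta)_j=b_j(2\eta_j\cos\omega_j-\eta_j^+-\eta_j^-)$.

Put $z=u+iv$, $w=u-iv$ and $I_j=u_j^2+v_j^2$. In the $j$-th component, $\mathcal J$ multiplies $z^\alpha w^\beta$ by
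$$2b_j\big(\cos\omega_j-\cos((\alpha-\beta)\cdot\omega)\big).$$
This vanishes exactly when $\alpha-\beta$ is plus or minus the $j$-th basis vector. We call these terms *resonant*. A real resonant series has components $p_j(I)u_j+q_j(I)v_j$. We call $X$ *reduced* if $X-u$ has no resonant terms.

With $d\theta$ the Haar probability measure, define
$$\langle\phi\rangle(r)=\int_{\mathbb T^d}\phi(R_\theta(r,0))\,d\theta .$$
This is a totally even series in $r\in\mathbb R^d$, and $\langle\phi^\pm\rangle=\langle\phi\rangle$. If all $\alpha_j$ are even, then
$$\langle u^\alpha\rangle=c_\alpha r^\alpha,\qquad c_\alpha=\prod_j2^{-\alpha_j}\binom{\alpha_j}{\alpha_j/2}\ge(|\alpha|+1)^{-d}. \tag{7}$$

The *averaged action* is $\mathcal S(\gamma,X)=\langle L_\gamma(X,X^+)\rangle$. For $g=O_{k+1}$ and $\eta=O_k$, the chain rule and the invariance of the average give
$$\begin{aligned}
\mathcal S(\gamma,X+\eta)&=\mathcal S(\gamma,X)+\langle E\cdot\eta\rangle+O_{2k},\\
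\mathcal S(\gamma+g,X)&=\mathcal S(\gamma,X)+\langle W\,g(X)\rangle+O_{2k+2},\\
r_j\partial_{r_j}\mathcal S(\gamma,X)&=\big\langle E\cdot(u_j\partial_{u_j}+v_j\partial_{v_j})X\big\rangle .
\end{aligned} \tag{8}$$
In particular, $\mathcal S=0$ for every solution, as observed in [T3].

The next two lemmas adapt Treschev's formal argument to this setting.

**Lemma 1.** *Let $(\gamma,X)$ be reversible, with $E=O_k$ and $k\ge2$. There are a totally even $g=O_{k+1}$ and an $\eta=O_k$ such that $(\gamma+g,X+\eta)$ is a reversible solution. In the symmetric case this solution is symmetric.*

*Proof.* By (8), $\mathcal S=O_{k+1}$. By (7) and (8), adding a totally even homogeneous polynomial of degree $k+1$ to $F$ makes $\mathcal S=O_{k+2}$. After this change we still have $E=O_k$.

Let $e$ be the part of $E$ of degree $k$. It is even in $v$, so its resonant part has components $p_j(I)u_j$. The last identity in (8) gives
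$$0=\langle e_ju_j\rangle=\tfrac12r_j^2\,p_j(r_1^2,\dots,r_d^2).$$
So $e$ has no resonant part, and $e=-\mathcal J\eta$ for a unique $\eta$ without resonant terms. This $\eta$ is real and inherits the symmetries of $e$. By (6), adding it to $X$ makes $E=O_{k+1}$. Repeat in each higher degree. ∎

**Lemma 2.** *(a) Every $X=u+O_2$ can be made reduced by composing it with a formal map $\Psi=\mathrm{id}+O_2$ that commutes with $R$.*

*(b) Let $2\le n\le\infty$. Suppose two reduced graph pairs satisfy $E=O_{n+1}$, and $\widetilde F-F$ is totally even. Then $\widetilde F-F=O_{n+2}$ and $\widetilde X-X=O_{n+1}$.*

*Proof.* (a) A resonant series is the $u$-component of the map with components $(p_ju_j+q_jv_j,\ p_jv_j-q_ju_j)$. This map commutes with $R$. Resonant terms can therefore be removed degree by degree.

(b) Suppose $\widetilde F-F=O_{k+1}$ and $\widetilde X-X=O_k$, with $2\le k\le n$. Let $g$ and $\eta$ be their parts of degrees $k+1$ and $k$. By (6), $\mathcal J\eta+\nabla g(u)=0$. Take the scalar product with $u$ and average. Since $\langle u\cdot\mathcal J\eta\rangle=\langle\eta\cdot\mathcal Ju\rangle=0$, we get $(k+1)\langle g(u)\rangle=0$. Thus $g=0$ by (7). Then $\mathcal J\eta=0$, and so $\eta=0$. Induct on $k$. ∎

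Applying (b) to $X$ and $X\circ\iota$ shows that a reduced graph pair with $E=O_{n+1}$ is reversible modulo $O_{n+1}$.

Theorems A and B will follow from the next statement.

**Theorem 3.** *Let $\omega$ be Bruno. For every reversible formal graph solution and every $N$, there is a convergent reversible graph solution that agrees with it up to degree $N$. In the symmetric case it can be chosen symmetric.*

## 3. The main estimate

Let $\mathbb B_\rho$ be the closed Euclidean ball of radius $\rho$ in $\mathbb C^d$ or $\mathbb C^{2d}$. We always take $\frac12\le\rho\le1$. The maps $R_\theta$ are unitary, so they preserve $\mathbb B_\rho$.

Write $|\phi|_\rho$ for the supremum norm on $\mathbb B_\rho$, and $|\phi|_{\rho,k}$ for the largest such norm of a derivative of order at most $k$. Put $K=2d+3$. Constants denoted by $C$ depend only on $d$, $b$ and $\omega$.

For $\phi=\sum\phi_\alpha\zeta^\alpha$, let $\widehat\phi=\sum|\phi_\alpha|\zeta^\alpha$. On $\mathbb C^{2d}$ this refers to the coordinates $\zeta=(u,v)$. If $\phi$ is holomorphic near $\mathbb B_\rho$ and $N\ge1$, then
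$$|\phi_\alpha\zeta^\alpha|_\rho\le|\phi|_\rho,\qquad |\widehat\phi|_\rho\le C|\phi|_{\rho,2d+1},\qquad |\phi_{\le N}|_{\rho,K}\le CN^C|\phi|_\rho . \tag{9}$$
The first bound is Cauchy's inequality. For the second, apply the first to $(\zeta\cdot\partial_\zeta)^{2d+1}\phi$ and sum over $\alpha$. For the third, the first gives $|\phi_{\le N}|_{\rho(1+1/N)}\le 3(N+1)^{2d}|\phi|_\rho$, and Cauchy's estimate then bounds the derivatives.

Let $\delta>0$ be a small constant, depending only on $d,b,\omega$, to be fixed in the next two proofs. Put $\gamma_0(a)=(a,0)$. A pair is *$\rho$-admissible* if:

1. $\mathcal L$ is holomorphic near the complex set $\{|P|,|P'|\le3\}$, and $|\mathcal L-\mathcal L_0|\le\delta$ there;
2. the pair is polynomial and normalized;
3. $|\gamma-\gamma_0|_{\rho,K}\le\delta$ and $|X-u|_{\rho,K}\le\delta$.

**Lemma 4.** *If $\delta$ is small enough, every $\rho$-admissible pair has the following properties.*

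*(a) $X(\mathbb B_\rho)\subset\mathbb B_\rho$.*

*(b) Put $\mathcal Ag=\langle W\,g(X)\rangle$. For every totally even formal series $g$ and every $N\ge2$,*
$$|g_{\le N}|_\rho\le CN^C\,|(\mathcal Ag)_{\le N}|_\rho .$$

*Proof.* Fix $\varepsilon\in(0,\frac1{3d})$ with $(1+\varepsilon)(1-3d\varepsilon)^{-d/2}\le\frac32$. Let $\mathcal D$ be the set of points $(u,v)\in\mathbb B_\rho$ with real nonnegative coordinates.

(a) Since the pair is normalized, every monomial of $X_j-u_j$ has degree at least 2 in $v$. Hence, on $\mathcal D$,
$$\widehat X_j-u_j\le\sum_{k,l}v_kv_l\,\widehat{\partial_{v_k}\partial_{v_l}X_j}\le C\delta|v|^2,$$
by (9). For small $\delta$ this gives
$$\widehat X_j\le U_j:=u_j+\varepsilon|v|^2\quad\text{on }\mathcal D .$$
On $\mathcal D$ we also have
$$|U|^2\le|u|^2+2\sqrt d\,\varepsilon|u||v|^2+d\varepsilon^2|v|^4\le|u|^2+3d\varepsilon|v|^2 .$$
Therefore
$$|U|^2+(1-3d\varepsilon)|v|^2\le\rho^2 . \tag{10}$$
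At any point of $\mathbb B_\rho$, $|X_j|$ is at most the value of $\widehat X_j$ at the moduli of the coordinates. So (10) proves (a).

(b) By (a), $|\gamma(X)|$ and $|\gamma(X^\pm)|$ are at most 2 on $\mathbb B_\rho$. Since $\partial_y\mathcal L_0=\frac12$, Cauchy's estimates for $\mathcal L-\mathcal L_0$ and the chain rule give $|W-1|_{\rho,K}\le C\delta$. By (9), $\widehat W\le1+\varepsilon$ on $\mathcal D$ when $\delta$ is small.

The map $(u,v)\mapsto(U,\sqrt{1-3d\varepsilon}\,v)$ is injective and has constant Jacobian $(1-3d\varepsilon)^{d/2}$. By (10), it sends $\mathcal D$ into $\mathcal D$. Thus, for every multi-index $\alpha$,
$$\int_{\mathcal D}U^\alpha\,du\,dv\le(1-3d\varepsilon)^{-d/2}\int_{\mathcal D}u^\alpha\,du\,dv .$$
The lowest-order term of $WX^\alpha$ is $u^\alpha$. Consequently
$$\int_{\mathcal D}\widehat{(WX^\alpha-u^\alpha)}\le\int_{\mathcal D}\big((1+\varepsilon)U^\alpha-u^\alpha\big)\le\frac12\int_{\mathcal D}u^\alpha . \tag{11}$$
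This bound is uniform in $\alpha$.

On series in $r$, define a weighted $\ell^1$ norm:
$$\|\phi\|=\sum_\alpha|\phi_\alpha|\,m_\alpha,\qquad m_\alpha=\int_{r\ge0,\ |r|\le\rho}r^\alpha\,r_1\cdots r_d\,dr .$$
Polar coordinates in each plane $(u_j,v_j)$ show, monomial by monomial, that
$$\|\langle\phi\rangle\|\le(2/\pi)^d\int_{\mathcal D}\widehat\phi\,du\,dv .$$
Equality holds for $\phi=u^\alpha$ when all $\alpha_j$ are even.

Let $\mathcal A_0g=\langle g(u)\rangle$. By (11),
$$\|(\mathcal A-\mathcal A_0)g\|\le\tfrac12\|\mathcal A_0g\|$$
for every totally even monomial $g$. Since $\mathcal A_0$ is diagonal and the norm is an $\ell^1$ norm, the same holds for every totally even polynomial.

The operator $\mathcal A$ does not lower degrees, so
$$(\mathcal Ag)_{\le N}=\mathcal A_0g_{\le N}+\big((\mathcal A-\mathcal A_0)g_{\le N}\big)_{\le N}.$$
Truncation does not increase $\|\cdot\|$. With (7), we obtain
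$$\|g_{\le N}\|\le(N+1)^d\|\mathcal A_0g_{\le N}\|\le2(N+1)^d\|(\mathcal Ag)_{\le N}\| .$$

It remains to compare the two norms on polynomials of degree at most $N$. By (9), $\|\phi\|\le(N+1)^d|\phi|_\rho$. Conversely, let $|\alpha|\le N$, and let $r^*$ maximize $r^\alpha$ on $\{r\ge0,\ |r|\le\rho\}$. This set contains the cube
$$(1-1/N)\,r^*+\big[0,\rho/(N\sqrt d)\big]^d,$$
on which $r^\alpha\ge\frac14(r^*)^\alpha$. Hence $m_\alpha\ge C^{-1}N^{-2d}(r^*)^\alpha$, which gives $|\phi|_\rho\le CN^{2d}\|\phi\|$. ∎

## 4. The iteration

**Proposition 5.** *Let $\delta$ be small enough. Let $(\gamma,X)$ be $\rho$-admissible, with $E(\gamma,X)=O_{n+1}$ and $n\ge2$. Then there is a normalized polynomial pair $(\gamma',X')$ such that*
$$E(\gamma',X')=O_{2n+1},\qquad \gamma'-\gamma=O_{n+1},\qquad X'-X=O_{n+1},$$
$$|\gamma'-\gamma|_{\rho,K}+|X'-X|_{\rho,K}\le n^{C_1}\Omega(4n).$$
*The constant $C_1$ depends only on $d,b,\omega$. In the symmetric case the new pair is symmetric.*

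*Proof.* Since $n\ge2$, we may absorb constant factors into $n^C$. By Lemma 4(a), $L_\gamma(X,X^+)$ and $E(\gamma,X)$ are holomorphic near $\mathbb B_\rho$ and bounded by $C$ on it.

Lemma 1 gives a reversible formal solution $(\gamma_*,X_*)$ with $X_*=X+O_{n+1}$ and $\gamma_*=\gamma+g$, where $g=O_{n+2}$ is totally even. We estimate this solution up to degree about $2n$.

**Step 1: the mirror.** Apply the first identity of (8) at the solution $(\gamma_*,X_*)$. It gives $\mathcal S(\gamma_*,X)=O_{2n+2}$. The second identity then gives
$$\mathcal Ag=-\mathcal S(\gamma,X)+O_{2n+2}.$$
We have $|\mathcal S(\gamma,X)|_\rho\le C$. By Lemma 4(b) and (9), the polynomial $\bar g=g_{\le2n+1}$ satisfies
$$|\bar g|_{\rho,K}\le n^C . \tag{12}$$

Define
$$e=E(\gamma,X)+\frac{d}{dt}\Big|_{t=0}E(\gamma+t\bar g,X).$$
By (3), $E(\gamma+\bar g,X)$ depends on $\bar g$ only through $\bar g(X)$, $\bar g(X^\pm)$ and $\nabla\bar g(X)$. These are all $O_{n+1}$, so the terms nonlinear in them are $O_{2n+2}$. The linear terms have coefficients bounded by $C$ on $\mathbb B_\rho$. Using (5), (12) and Lemma 4(a), we get
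$$E(\gamma_*,X)=e+O_{2n+1},\qquad e=O_{n+1},\qquad |e|_\rho\le n^C . \tag{13}$$

**Step 2: the conjugacy.** Put $\Phi=(X,X^+)$ and $\Phi_*=(X_*,X_*^+)$. They are formally invertible because $\sin\omega_j\ne0$. Set
$$\Psi=\Phi^{-1}\circ\Phi_*=\mathrm{id}+\xi,\qquad \widetilde\Psi=R\circ\Psi\circ R^{-1},\qquad \sigma=\widetilde\Psi-\Psi .$$
Both $\xi$ and $\sigma$ are $O_{n+1}$. By definition,
$$X_*=X\circ\Psi,\qquad X_*^+=X^+\circ\Psi .$$
Composing these two identities with $R^{-1}$ gives
$$X_*^-=X^-\circ\widetilde\Psi,\qquad X_*=X\circ\widetilde\Psi .$$
It follows that
$$DX\,\sigma=O_{2n+2},\qquad X_*^-=X^-\circ\Psi+D(X^-)\,\sigma+O_{2n+2}.$$
Substitute into $E(\gamma_*,X_*)=0$. With $H=\partial_2\partial_1L_\gamma(X,X^-)$, we obtain
$$0=E(\gamma_*,X)\circ\Psi+H\,D(X^-)\,\sigma+O_{2n+1}.$$
By (13), $E(\gamma_*,X)\circ\Psi=e+O_{2n+1}$. Therefore
$$M\sigma=\begin{pmatrix}0\\-e\end{pmatrix}+O_{2n+1},\qquad M=\begin{pmatrix}DX\\H\,D(X^-)\end{pmatrix}.$$
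On $\mathbb B_\rho$, the matrix $M$ is within $C\delta$ of the constant invertible matrix
$$\begin{pmatrix}\mathrm{Id}&0\\-\operatorname{diag}(b_j\cos\omega_j)&-\operatorname{diag}(b_j\sin\omega_j)\end{pmatrix}.$$
For small $\delta$ we thus have $|M^{-1}|_\rho\le C$, and so $|\sigma_{\le2n}|_\rho\le n^C$.

For $k\in\mathbb Z^d$ put
$$\xi^k=\int_{\mathbb T^d}e^{-ik\cdot\theta}\,R_\theta\circ\xi\circ R_{-\theta}\,d\theta,$$
and define $\sigma^k$ in the same way. Then $\sigma^k=(e^{ik\cdot\omega}-1)\xi^k$, and $|\sigma^k_{\le2n}|_\rho\le|\sigma_{\le2n}|_\rho$. Only modes with $|k|_1\le2n+1$ occur in degrees at most $2n$. Hence
$$|(\xi-\xi^0)_{\le2n}|_\rho\le n^C\,\Omega(4n). \tag{14}$$

We now remove $\xi^0$. By reversibility, composing $\Phi$ or $\Phi_*$ on the right with $\iota R$ exchanges its two components. So $\Psi$ commutes with $\iota R$. Since $\iota R_\theta=R_{-\theta}\iota$, the average $\xi^0$ also commutes with $\iota R$. It commutes with every $R_\theta$, and hence with $\iota$.

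By (4), we may therefore replace $X_*$ by $X_*\circ(\mathrm{id}-\xi^0)$ and still have a reversible solution with the same $\gamma_*$. The new $X_*$ equals $X+DX\,(\xi-\xi^0)+O_{2n+1}$. By (14) and (9), the polynomial $\bar\eta=(X_*-X)_{\le2n}$ satisfies
$$|\bar\eta|_{\rho,K}\le n^C\,\Omega(4n). \tag{15}$$

**Step 3: restoring the normalization.** Put $\kappa(a)=\bar\eta(a,0)$, so that $\kappa=O_{n+1}$. Define
$$\gamma'=\gamma+(0,\bar g)+(D\gamma\,\kappa)_{\le2n+1},\qquad X'=X+\bar\eta-(\kappa\circ X)_{\le2n}.$$
Then $X'$ is even in $v$, and $X'(u,0)=u$.

By (4), the pair $\big(\gamma_*\circ(\mathrm{id}+\kappa),\ (\mathrm{id}+\kappa)^{-1}\circ X_*\big)$ is a solution. It differs from $(\gamma',X')$ by $(O_{2n+2},O_{2n+1})$. So $E(\gamma',X')=O_{2n+1}$ by (5).

Lemma 4(a) gives $|\kappa\circ X|_\rho\le|\kappa|_\rho\le|\bar\eta|_\rho$. The required estimate now follows from (9), (12) and (15).

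In the symmetric case every step preserves the symmetry. For the removal of $\xi^0$, note that the maps $(u,v)\mapsto(\varsigma u,\varsigma v)$ are among the $R_\theta$. ∎

### Proof of Theorem 3

For $n=2^m$, define $q_m\in(0,1)$ by
$$q_m^{-n}=2^K\,n^{C_1+1}\,\Omega(4n).$$
The Bruno condition gives $\sum_m\log(1/q_m)<\infty$. Choose $m_0$ so that
$$2^{m_0}\ge\max(N,K),\qquad \prod_{m\ge m_0}q_m\ge\tfrac12,\qquad \sum_{m\ge m_0}2^{-m}\le\tfrac\delta2 .$$

Let $((\mathrm{id},F),\chi)$ be the given formal solution, and put $h(a)=\chi(a,0)$. By (4), $((h,F\circ h),\,h^{-1}\circ\chi)$ is a normalized solution. Truncate it at degree $2^{m_0}+1$. By (5), we get a normalized polynomial pair with $E=O_{2^{m_0}+1}$. Denote it again by $((h,F),X)$.

For $t>0$, replace $\mathcal L,h,F,X$ respectively by
$$t^{-2}\mathcal L(tx,t^2y,tx',t^2y'),\qquad t^{-1}h(ta),\qquad t^{-2}F(ta),\qquad t^{-1}X(tu,tv).$$
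This replaces $E$ by $t^{-1}E(tu,tv)$. It leaves $\mathcal L_0$ unchanged, and hence also $\delta$, $C_1$ and $m_0$. As $t\to0$, the rescaled data tend to $\mathcal L_0,\gamma_0,u$, uniformly on bounded complex sets. Fix $t$ so small that the pair is $1$-admissible with $\delta/2$ in place of $\delta$.

Set $\rho_{m_0}=1$ and $\rho_{m+1}=q_m\rho_m$, so that all $\rho_m\ge\frac12$. Suppose the $m$-th pair is $\rho_m$-admissible, with $E=O_{n+1}$ and $n=2^m$. Proposition 5 gives the next pair. The correction is $O_{n+1}$. By the Schwarz lemma applied to its derivatives, its norm $|\cdot|_{\rho_{m+1},K}$ is at most
$$q_m^{\,n-K}\,n^{C_1}\,\Omega(4n)\le2^{-m}.$$
These bounds sum to at most $\delta/2$. So the next pair is $\rho_{m+1}$-admissible, and the induction continues.

The pairs converge uniformly on $\mathbb B_{1/2}$. The limit is holomorphic in the interior and agrees with the $m$-th pair up to degree $2^m$. By (5), it is a solution. Undo the scaling and pass to the graph pair $((\mathrm{id},F\circ h^{-1}),\,h\circ X)$. This solution is convergent and reversible, has the prescribed $N$-jet, and is symmetric in the symmetric case. ∎

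## 5. Proofs of Theorems A and B

### Proof of Theorem A

Define the coordinate $y$ by $x_{d+1}=1-\frac12\sum s_jx_j^2+\frac12y$, and put
$$\mathcal L=\sqrt{|x-x'|^2+(x_{d+1}+x'_{d+1})^2}-2 .$$
This has the form (2) with $b_j=\frac12$. For graph pairs, $E=0$ is equation (1).

Lemma 1, applied to $(\gamma_0,u)$, gives a symmetric reversible formal graph solution. Theorem 3 then gives a symmetric convergent one. By Lemma 2, all formal graph solutions with totally even $F$ have the same $F$. Hence the mirror of the convergent solution is $f_\omega$. Finally, $(\chi,\chi^+)$ is a local analytic diffeomorphism, since $\sin\omega_j\neq0$. ∎

### Proof of Theorem B

Let the segment join $0\in\Gamma$ to $(0,-\ell)\in\Gamma'$. Write $\Gamma$ as $x_{d+1}=f_2(x)+O_3$, with $f_2$ quadratic, and put $y=2(x_{d+1}-f_2(x))$. Then $\Gamma$ is a graph $y=F(x)=O_3$.

Parametrize $\Gamma'$ by its horizontal coordinate $q$, of weight 1. Consider the broken line from $P$ to $P'$ through the point $q$ of $\Gamma'$. Up to terms of weight at least 3, its length is
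$$2\ell+\tfrac12(y+y')+\tfrac12(H_0x\cdot x+H_0x'\cdot x')-\ell^{-1}(x+x')\cdot q+H_1q\cdot q,$$
where $H_0,H_1$ are symmetric matrices. The linearized reflection laws for successive impacts are
$$2\ell H_0x^{(k)}=q^{(k-1)}+q^{(k)},\qquad 2\ell H_1q^{(k)}=x^{(k)}+x^{(k+1)}.$$
If $H_1q=0$ for some $q\ne0$, then $x^{(k)}=0$, $q^{(k)}=(-1)^kq$ solves these equations. The return map would then have eigenvalue $-1$, contrary to nonresonance. So $H_1$ is invertible.

Let $2\ell+\mathcal L(P,P')$ be the critical value of the length with respect to $q$. Then $\mathcal L$ is analytic and symmetric in $P,P'$. Up to terms of weight at least 3,
$$\mathcal L=\tfrac12(y+y')+\tfrac12(Ax\cdot x+Ax'\cdot x')-Bx\cdot x',\qquad B=(2\ell^2H_1)^{-1},$$
with $A$ symmetric. For any mirror $y=O_3$ placed opposite $\Gamma'$, two consecutive impacts $(x,x')$ on it are analytic coordinates on the phase space, and $L_\gamma$ generates the return map.

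The eigenvalue assumption gives $\det(A-B\cos\omega_j)=0$. The $d$ numbers $\cos\omega_j$ are distinct, so the corresponding real null vectors form a $B$-orthogonal basis. In this basis $\mathcal L$ has the form (2).

By nonresonance, the quadratic terms of the return map can always be removed by a conjugacy. So the first assertion of the theorem is the case $n=2$ of the second.

Let $X$ be the first component of a conjugacy modulo $O_{n+1}$. Then the second component is $X^++O_{n+1}$, and $E((\mathrm{id},F),X)=O_{n+1}$. The linear part of $X$ lies in $\ker\mathcal J$ and has no zero component. Composing with a linear map that commutes with $R$, we arrange that $X=u+O_2$.

Now reduce $X$ and truncate it at degree $n$. By Lemma 2, it becomes reversible. Lemma 1 extends the pair to a reversible formal graph solution, changing $F$ only by $O_{n+2}$. Theorem 3 with $N=n+1$ gives the analytic mirror $\widetilde\Gamma$ and the conjugacy. ∎

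## 6. Generic divergence

Take $d=1$ until the end of the proof of Theorem C. Put
$$\lambda=-e^{i\omega},\qquad \nu=\lambda-1,\qquad [m]=\frac{\lambda^m-1}{\lambda-1}\in\mathbb Z[\lambda^{\pm1}].$$

### The recursion in polar coordinates

Write the upper mirror as $(1+y(t))(\sin t,\cos t)$. The even series $y$ and $f_\omega$ determine each other through
$$f_\omega\big((1+y(t))\sin t\big)=(1+y(t))\cos t .$$
By the implicit function theorem, one converges if and only if the other does.

Parametrize the lower mirror as the image of the upper one under $P\mapsto-P$. This changes the sign of every second impact coordinate. Since $\chi$ is odd, it replaces $R$ by $-R$, the rotation with multiplier $\lambda$. The chord length is $2+G(y(t),y(t'),Q(t'-t))$, where
$$Q(s)=1-\cos s=\sum_j Q_js^j,$$
$$G(y,y',c)=\sqrt{(2+y+y')^2-2(1+y)(1+y')c}-2=y+y'-\tfrac c2+\dots$$
The coefficients of $G$ lie in $\mathbb Z[\frac12]$.

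Let $t=\tau(u,v)$ be the formal conjugacy in this parameter. By Lemma 2, applied in these coordinates, we may take $\tau$ reduced. It is then odd, and it is even in $v$.

In this section we use the rescaled quantities
$$z=\tfrac\nu2(u+iv),\quad w=\tfrac\nu2(u-iv),\quad T=\nu\tau,\quad Y(s)=y(s/\nu)=\sum_j Y_js^j .$$
Thus $T=z+w+T_3+T_5+\dots$, where $T_k$ is homogeneous of degree $k$ and symmetric in $z,w$. Put
$$\phi^\pm=\phi(\lambda^{\pm1}z,\lambda^{\mp1}w),\qquad \Delta\phi=\frac{\phi^+-\phi}{\nu},\qquad \Delta^*\phi=\frac{\phi^--\phi}{\nu}.$$
The operators $\Delta$ and $\Delta^*$ multiply $z^aw^b$ by $[a-b]$ and $[b-a]$. The action density and the conjugacy equation become
$$\Lambda(Y,T)=G\big(Y(T),Y(T^+),Q(\Delta T)\big),$$
$$E(Y,T):=(G_1+G_2^-)\,Y'(T)+\Delta^*\big(G_3\,Q'(\Delta T)\big)=0 .$$
Here the $G_i$ are the partial derivatives of $G$, evaluated at the arguments in $\Lambda$.

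Degree one gives $Y_2=-1/(8\lambda)$. The linear part of $E$ is now $\mathcal J=4Y_2-\frac12\Delta^*\Delta$. It multiplies $z^aw^b$ by $\mu_{a-b}$, where
$$\mu_m=\mu_{-m}=\tfrac12\lambda^{-m}[m-1][m+1].$$
In odd degree $k\ge3$ the equation reads
$$\mathcal JT_k+2(k+1)Y_{k+1}(z+w)^k=\tfrac{k+1}2\,Q_{k+1}\,\Delta^*\big((z-\lambda^{-1}w)^k\big)+P_k . \tag{16}$$
The coefficients of $P_k$ are polynomials over $\mathbb Z[\frac12,\lambda^{\pm1}]$ in the coefficients of $Y_{<k}$, $T_{<k}$ and $Q_{<k}$.

The coefficient of $z^{(k+1)/2}w^{(k-1)/2}$ in (16) determines $Y_{k+1}$, by division by $2(k+1)\binom{k}{(k+1)/2}$. Then $T_k$ is found by dividing by the $\mu_m$ with $m$ odd and $3\le|m|\le k$. So all coefficients of $Y$ and $T$ belong to $\mathbb Q(\lambda)$. The identities between them hold for infinitely many $\lambda$, and therefore hold as identities of rational functions.

Let $\Pi$ be the projection onto the monomials $z^aw^b$ with $\lambda^{a-b}=1$. The next lemma also applies when $\lambda\neq1$ is a root of unity.

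**Lemma 6.** *If $k\ge3$ is odd and $E(Y,T)=O_{2k}$, then*
$$\Pi\Lambda(Y,T_{<k})=\tfrac12\,\Pi(T_k\,\mathcal JT_k)+O_{2k+1}.$$

*Proof.* Since $\Pi\phi^\pm=\Pi\phi$, the variation of $\Pi\Lambda$ with respect to $T$ in a direction $\eta$ is $\Pi(E\eta)$. Taking $\eta=(z\partial_z+w\partial_w)T$ shows that $\Pi\Lambda(Y,T)=O_{2k+1}$.

Now expand $\Pi\Lambda(Y,T-\eta)$ with $\eta=T-T_{<k}$. The linear term and the terms of order at least three in $\eta$ are $O_{3k}$. The quadratic term is $\frac12\Pi(T_k\mathcal JT_k)+O_{2k+1}$. ∎

**Proposition 7.** *Let $p$ be an odd prime and $\lambda_0$ a primitive $p$-th root of unity. Then some $Y_j$ with $j\le4p-2$ has a pole at $\lambda_0$.*

*Proof.* For odd $m$ with $3\le|m|\le2p-3$, neither $m-1$ nor $m+1$ is divisible by $p$, so $\mu_m(\lambda_0)\ne0$. On the other hand, $\mu_{2p-1}$ has a simple zero at $\lambda_0$.

By (16), all coefficients of $Y_{\le2p}$ and $T_{\le2p-1}$ are regular at $\lambda_0$, except possibly those of $z^{2p-1}$ and $w^{2p-1}$. These two equal $\beta/\mu_{2p-1}$, where $\beta$ is regular at $\lambda_0$.

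We claim that $\beta(\lambda_0)\ne0$. Granting this, apply Lemma 6 with $k=2p-1$ and $\lambda$ not a root of unity. It shows that the coefficient of $(zw)^{2p-1}$ in $\Lambda(Y,T_{<2p-1})$ equals
$$\frac{\beta^2}{\mu_{2p-1}}+(\text{a function regular at }\lambda_0).$$
So this coefficient has a pole. It is a polynomial in $\lambda^{\pm1}$ and the coefficients of $Y_{\le4p-2}$ and $T_{<2p-1}$. Those of $T_{<2p-1}$ are regular, so some $Y_j$ has a pole.

To prove the claim, suppose that $\beta(\lambda_0)=0$. We can then specialize $Y_{\le2p}$ and $T_{\le2p-1}$ at $\lambda=\lambda_0$. This gives polynomials, still called $Y$ and $T$, with $E(Y,T)=O_{2p+1}$. Put $Z=T_{<p}$. By Lemma 6,
$$\Pi\Lambda(Y,Z)=\tfrac12\,\Pi(T_p\,\mathcal JT_p)+O_{2p+1}. \tag{17}$$

Let $\mathcal O=\mathbb Z_{(p)}[\lambda_0]$, where $\mathbb Z_{(p)}$ is the ring of rationals with denominator prime to $p$. Call a series *integral* if its coefficients lie in $\mathcal O$. The number $p$ is not a unit of $\mathcal O$. If $p\nmid m$, then $[m]$ is a unit, because $\lambda_0$ is a power of $\lambda_0^m$. So $\mu_m$ is a unit for odd $m$ with $3\le|m|\le2p-3$.

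Since $Q_{<p}$ is integral, (16) for $k\le p-2$ shows that $Y_{<p}$ and $Z$ are integral. Also, $pQ_j\in\mathcal O$ for $j<2p$, while $p^2Q_{2p}=\pm p^2/(2p)!$ is a unit.

Modulo $O_{2p+2}$, the terms of $Y$ and $Q$ of degree greater than $p$ enter $\Lambda$ linearly. Thus
$$\Lambda(Y,Z)=H_0+\sum_{p<j\le2p}\Big(Y_j\big(H_1Z^j+H_2(Z^+)^j\big)+Q_jH_3(\Delta Z)^j\Big)+O_{2p+2}, \tag{18}$$
where the series $H_i$ are integral, $H_1(0)=H_2(0)=1$, and $H_3(0)=-\frac12$.

*Step 1: $pY_m\in\mathcal O$ for even $m$ with $p<m<2p$.* The $p$-th power of an integral series without constant term lies in the ideal $(p,z^p,w^p)$ of $\mathcal O[[z,w]]$. Since $m/2<p$, the coefficient of $(zw)^{m/2}$ in any element of this ideal lies in $p\mathcal O$.

By (17), the coefficient of $(zw)^{m/2}$ in (18) is zero. The terms with $j>m$ contribute nothing to it. The series $H_0$ and the terms with $Q_j$, $j\le m$, contribute elements of $\mathcal O$. By induction on $m$, so do the terms with $Y_j$, $j<m$. Hence $2\binom m{m/2}Y_m\in\mathcal O$. The prime $p$ divides $\binom m{m/2}$ exactly once, so $pY_m\in\mathcal O$.

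*Step 2: the term $T_p$.* Multiply (16) for $k=p$ by $p$. By Step 1, $\mathcal J(pT_p)$ is integral, and modulo $p$ it is a combination of $z^p$ and $w^p$. The polynomial $T_p$ is symmetric and has no resonant terms, and the relevant $\mu_m$ are units. So $pT_p$ is integral, and for some $c\in\mathcal O$,
$$pT_p\equiv c\,(z^p+w^p),\qquad p^2\,T_p\,\mathcal JT_p\equiv\mu_pc^2(z^p+w^p)^2\pmod p .$$

*Step 3: degree $2p$.* Multiply the part of (17) of degree $2p$ by $p^2$. By (18) and Steps 1 and 2, the polynomial
$$2p^2Y_{2p}\,\Pi(z+w)^{2p}-\tfrac12p^2Q_{2p}\,\Pi(z-\lambda_0^{-1}w)^{2p}-\tfrac12\mu_pc^2(z^p+w^p)^2$$
has coefficients in $p\mathcal O$. Its coefficient of $z^{2p}$ shows that $p^2Y_{2p}\in\mathcal O$. Reducing modulo $p$ and using $\lambda_0^p=1$, we get
$$A\,(z^p+w^p)^2\equiv B\,(z^p-w^p)^2\pmod p,$$
where $A\in\mathcal O$ and $B=\frac12p^2Q_{2p}$ is a unit. The coefficients of $z^{2p}$ and $z^pw^p$ give $A\equiv B$ and $2A\equiv-2B$. So the unit $4B$ lies in $p\mathcal O$. This contradiction proves the claim. ∎

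### Proof of Theorem C

For an integer $M\ge1$, let $\mathcal U_M$ be the set of $\lambda$ on the unit circle such that $|Y_j(\lambda)|>M^j$ for some $j$, the value $\infty$ being allowed. This set is open. By Proposition 7 it contains every root of unity of odd prime order, so it is dense.

Remove all roots of unity from $\bigcap_M\mathcal U_M$. What remains is a dense $G_\delta$ set on which $Y$ diverges. There $y$ and $f_\omega$ diverge too. This proves the theorem for $d=1$.

For $d>1$, restrict a symmetric formal solution to the plane $u_j=v_j=0$, $j\ge2$. By symmetry, $\chi_j=0$ there for $j\ge2$, so the restriction solves the planar problem. Uniqueness gives $f_\omega(x_1,0,\dots,0)=f_{\omega_1}(x_1)$. Since the nonresonant vectors form a dense $G_\delta$ set, the theorem follows. ∎

## 7. Closed tables: proof of Corollary D

Let $f_e=(1-\sum s_jx_j^2)^{1/2}$ be the upper half of the osculating ellipsoid. We first check that $f_\omega\ne f_e$. By the restriction just used, we may take $d=1$. Since $\chi=u+O_3$, (8) gives $\langle L(u,u^+)\rangle=2+O_6$. Write $s=s_1$, and let $f_4$ be the coefficient of $x^4$ in $f_\omega$. The terms of degree four give
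$$\tfrac34f_4+\tfrac1{32}s^2(4s-1)=0 .$$
The coefficient of $x^4$ in $f_e$ is $-s^2/8$. The difference is $s^2(1-s)/6$, which is not zero. Hence a table that contains the two mirrors and is symmetric in the coordinate hyperplanes is not an ellipsoid.

Let $\vartheta$ be a smooth, totally even cutoff function, equal to 1 near $0$ and supported in the unit ball. On the ellipsoid, replace the graphs $\pm f_e$ by
$$\pm\big(f_e+\vartheta(x/\epsilon)(f_\omega-f_e)\big).$$
Since $f_\omega-f_e=O_4$, this change tends to zero in $C^2$ as $\epsilon\to0$. For small $\epsilon$ the table is therefore strictly convex. Theorem A gives the conjugacy.

Now let $d=1$. We have $\mu_m(1)=(m^2-1)/2\ne0$ for $|m|\ge3$. By (16), every $Y_j$ is regular at $\lambda=1$. So each Taylor coefficient $\nu^jY_j$ of $y$ tends to zero as $\lambda\to1$, in agreement with a formal observation in [T3].

Fix $k\ge2$. Consider the $\pi$-periodic polar radius given for $|t|\le\pi/2$ by
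$$1+\vartheta(t)\,y_{\le k}(t)+\vartheta(t/\epsilon)\,\big(y(t)-y_{\le k}(t)\big).$$
It equals $1+y(t)$ near $t=0$. Choose first a Bruno $\omega$ close to $\pi$, and then $\epsilon$ small. The radius is then as close to 1 in $C^k$ as we wish. Since $k$ is arbitrary, these tables accumulate on the disc in the $C^\infty$ topology. ∎
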